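\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{setup}[thm]{Setup}
\newtheorem{note}[thm]{}
\numberwithin{equation}{section}
\def\C{\mathbb{C}} \def\PP{\mathbb{P}}
\def\cA{\mathcal{A}} \def\cD{\mathcal{D}} \def\cI{\mathcal{I}}
\def\cJ{\mathcal{J}} \def\cL{\mathcal{L}} \def\cO{\mathcal{O}}
\def\cU{\mathcal{U}} \def\cV{\mathcal{V}} \def\cW{\mathcal{W}}
\def\fo{\mathfrak{o}} \def\fm{\mathfrak{m}} \def\fp{\mathfrak{p}}
\def\fl{\mathfrak{l}} \def\sltwo{\mathfrak{sl}_2}
\def\spec{\operatorname{Spec}} \def\prim{\operatorname{Prim}}
\def\pspec{\operatorname{PSpec}} \def\pprim{\operatorname{PPrim}}
\def\GK{\operatorname{GKdim}} \def\Mat{\operatorname{Mat}}
\def\Hom{\operatorname{Hom}} \def\Ext{\operatorname{Ext}}
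\def\Cas{\operatorname{Cas}}

\begin{document}

\title{Semiclassical Limits of Elliptic Quantum Affine Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The prime and primitive spectra of the $n$-dimensional Sklyanin algebra $Q_n(E,\eta)$ are determined, with their topologies, for every $n\ge3$ and all but countably many $\eta$. For odd $n$, they are homeomorphic to the Poisson prime and Poisson primitive spectra of the semiclassical limit, and the primitive spectrum is the space of symplectic cores in $\C^n$. For even $n$, no such homeomorphisms exist. The failure is caused by four infinite sequences of graded prime ideals, indexed by the finite dimensional simple $\sltwo$-modules, in which the $j$-th term has Goldie rank $j$.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the ideal theory of the Sklyanin algebras, the elliptic quantizations of affine $n$-space. We list their prime ideals, for generic parameter, and we decide when the list agrees with the one predicted by the semiclassical limit.

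\begin{note} {\bf History and context.}
The orbit method predicts that the primitive ideals of a quantization match the symplectic leaves of its semiclassical limit. Goodearl and Letzter \cite{GL}, building on \cite{OPS}, proved a sharp form of this prediction for the quantum affine spaces $\cO_{\mathbf q}(k^n)$ with torsionfree parameters. There the prime and primitive spectra are homeomorphic to their Poisson counterparts, and the symplectic cores of Brown and Gordon \cite{BGor} take the place of leaves. Goodearl \cite[Conjecture 9.1]{Goo} conjectured that the same holds for generic quantized coordinate rings in general; see \cite{Fry} for $SL_3$. The algebras in this line of work carry a large torus action, which is the main tool for finding their prime ideals.

Affine space also has quantizations attached to an elliptic curve $E$, for which only the scaling action is available. These are the Sklyanin algebras $Q_n(E,\eta)$ of Odesskii and Feigin \cite{OF}. They are noetherian domains with the homological properties of polynomial rings \cite{TV}. Their ideal theory was worked out by Artin, Tate and Van den Bergh for $n=3$ \cite{ATV}, and by Levasseur, Smith and Staniszkis for $n=4$ \cite{LS}, \cite{SS}. For general $n$, Odesskii and Feigin found central elements, as well as families of modules attached to the secant varieties of $E$ (see \cite{OF}, \cite{Ode}, \cite{Sta}). The symplectic leaves are also known \cite{FO}, \cite{Pol}, \cite{CKS}. To our knowledge, the prime ideals had not been determined for any $n\ge5$.
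\end{note}

\begin{note} {\bf Results of this paper.}
Let $Q=Q_n(E,\eta)$, where $n\ge3$ and $\eta$ avoids a countable subset of $\C$, and let $R=\cO(\C^n)$ be the semiclassical limit.

For $n=2m+1$, there is a central element $c$ of degree $n$, and the prime ideals of $Q$ are $0$, the ideals $(c-\lambda)Q$ for $\lambda\in\C^\times$, and a chain $cQ=I_m\subset\dots\subset I_0$ quantizing the secant varieties. The conclusions of Goodearl's conjecture hold (Theorem \ref{odd} and Corollary \ref{cores}).

For even $n$, the center and the secant varieties do not account for all primes. There are also graded primes $P_{\omega,j}$ of Goldie rank $j$, one for each $2$-torsion point $\omega$ of $E$ and each $j\ge1$. Above each of them lies a one-parameter family of maximal ideals. This completes the list, and the conclusions of the conjecture fail (Theorem \ref{even}).

Thus the orbit method, in its topological form, is valid for the generic $n$-dimensional Sklyanin algebra exactly when $n$ is odd. Our method does not identify the excluded countable set, and so we do not obtain these results for every $\eta$ of infinite order.
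\end{note}

\begin{note}
Section 2 constructs the semiclassical limit and records its geometry. In Section 3, a weight argument shows that each secant variety carries exactly one prime ideal. In Section 4, the primes $P_{\omega,j}$ are constructed by means of a quantum matrix factorization, and Section 5 assembles the spectra. The study of ideals through completions at symplectic leaves follows ideas of Losev \cite{Los1}, \cite{Los2}.
\end{note}

\begin{note}
For a Poisson algebra $R$, we write $\pspec R$ for the space of prime Poisson ideals. The largest Poisson ideal inside a maximal ideal is called \emph{Poisson primitive}, and these ideals form $\pprim R$. The fibers of the resulting map $\operatorname{Max}R\to\pprim R$ are the \emph{symplectic cores}; the set of cores is given the quotient Zariski topology. A Poisson subvariety passing through a point where the bracket has rank $r$ has dimension at least $r$.
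\end{note}

\section{Construction of the Semiclassical Limit}

\begin{setup} The following notation is fixed throughout.

(i) $n\ge3$ and $m=\lfloor(n-1)/2\rfloor$. When $n$ is even, $\ell=n/2=m+1$.

(ii) $E=\C/\Gamma$ is an elliptic curve, and $\theta$ is an odd theta function whose zeros are simple and form the lattice $\Gamma$. For a tuple $z=(z_i)$, set $|z|=\sum z_i$ and $\Delta(z)=\prod_{i<j}\theta(z_i-z_j)$.

(iii) $\Theta_r(a)$ is the span of the products $\prod_{i=1}^r\theta(z-a_i)$ with $\sum a_i=a$. It is the space of sections of a line bundle of degree $r$, and a nonzero member has $r$ zeros modulo $\Gamma$, with sum $a$. For a basis $\phi_1,\dots,\phi_r$,
\begin{equation}\label{det}
\det\bigl(\phi_p(z_i)\bigr)=\kappa\,\theta(|z|-a)\,\Delta(z),\qquad \kappa\in\C^\times .
\end{equation}

(iv) $V=\Theta_n(0)=H^0(E,\cL)$, where $\deg\cL=n$.
\end{setup}

\begin{note}
(Following \cite[\S2]{Ode}, up to a shift of variables.) Let $S_N$ be the space of symmetric functions on $\C^N$ lying in $V$ in each variable. Let $\eta\in\C$ and $\tau=n\eta$. For $f\in S_a$ and $g\in S_b$, set
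\begin{equation}\label{shuffle}
(f*g)(z)=\sum_{I,J}f(z_I+b\eta)\,g(z_J-a\eta)\prod_{i\in I,\ j\in J}\frac{\theta(z_i-z_j-\tau)}{\theta(z_i-z_j)},
\end{equation}
summed over the decompositions of $\{1,\dots,a+b\}$ into sets $I,J$ of sizes $a,b$. This is an associative product on $\bigoplus S_N$. At $\eta=0$ it gives the polynomial ring $R=S(V)$. For generic $\eta$, the Sklyanin algebra $Q_n(E,\eta)$ is the algebra generated by $V$ whose relations are the kernel of $*:V\otimes V\to S_2$.

Translation by the $n$-torsion points of $E$ gives an action of a finite Heisenberg group. This action preserves $*$ and is irreducible on $V$.
\end{note}

\begin{note}\label{formal}
Let $\fo=\C[[h]]$. Expanding \eqref{shuffle} at $\eta=h$ makes $\cA=\bigoplus S_N\otimes\fo$ a graded $\fo$-algebra with $\cA/h\cA=R$. The bracket $\{\bar a,\bar b\}=\overline{h^{-1}[a,b]}$ makes $R$ the \emph{semiclassical limit}. By Nakayama's lemma, $\cA$ is generated by $V$ and has quadratic relations, because $R$ does.

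Let $K=\bigcup_r\C((h^{1/r}))$, an algebraically closed field, and let $A=\cA\otimes_\fo K$. We freely enlarge $\fo$ to a ring $\C[[\varpi]]$ with $\varpi=h^{1/r}$; commutators in $\cA$ remain divisible by $h$. A graded subspace $P\subseteq A$ has a \emph{reduction} $\bar P\subseteq R$, obtained in each degree as the image of $P\cap\cA$ for $\fo$ large enough. It has the same Hilbert series as $P$. Applying this to one-sided ideals shows that $A$ is noetherian.

If $P$ is a graded ideal, then $\bar P$ is a Poisson ideal. Its zero set $\cV(P)\subseteq\C^n$ is a cone whose irreducible components are Poisson, and $\dim\cV(P)=\GK A/P$. A nonzero ideal in a prime noetherian algebra contains a regular element, and so
\begin{equation}\label{drop}
P\subsetneq P'\ \text{graded, } P\text{ prime}\quad\Longrightarrow\quad\dim\cV(P')<\dim\cV(P).
\end{equation}
\end{note}

\begin{lem}\label{transfer}
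For all but countably many $\eta\in\C$, there is a field isomorphism $\C\to K$ which extends to an isomorphism of graded rings $Q_n(E,\eta)\to A$.
\end{lem}

\begin{proof}
Away from a discrete set of values of $\eta$, not containing $0$, the spaces of relations form a holomorphic family in a Grassmannian. The Zariski closure $X$ of this family is irreducible and is defined over a countable algebraically closed field $k_0$. Each proper $k_0$-subvariety of $X$ contains the relations for only countably many $\eta$, and it does not contain the relations of $A$. So, outside a countable set, $Q_n(E,\eta)$ and $A$ give $k_0$-embeddings of $k_0(X)$ into $\C$ and $K$. Both fields are algebraically closed with the cardinality of the continuum, so the two embeddings differ by an isomorphism $\C\to K$.
\end{proof}

We call these values of $\eta$ \emph{generic}, and we work with $A$ until Section 5.

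\begin{note}\label{geometry}
Identify $\PP=\operatorname{Proj}R$ with the projective space of $\Ext^1(\cL,\cO_E)$. A nonzero vector $y\in\C^n$, also regarded as a point of $\PP$, determines an extension $0\to\cO_E\to F_y\to\cL\to0$. Let $\Sigma_d\subseteq\C^n$ be the cone over the closure of the union of the spans of $d$ points of $E\subset\PP$. Put $\Sigma_0=\{0\}$, and let $\fp_d$ be the ideal of $\Sigma_d$. We use the following known facts.

(i) For $1\le d\le m$, the cone $\Sigma_d$ is irreducible of dimension $2d$ and is smooth outside $\Sigma_{d-1}$. The ideal $\fp_m$ is generated by one form of degree $n$ if $n$ is odd, and by two forms of degree $\ell$ if $n$ is even \cite{BH}, \cite{Fis}.

(ii) For $1\le d\le m$, we have $y\in\Sigma_d\setminus\Sigma_{d-1}$ if and only if $F_y$ is a direct sum of line bundles of degrees $d$ and $n-d$. For $y\notin\Sigma_m$, the bundle $F_y$ is semistable \cite{FO}, \cite{CKS}.

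(iii) The bracket induced on $\PP$ is, up to a scalar, the one constructed from vector bundles in \cite{FO}, \cite{Pol}; see \cite{HP}. Its \emph{conormal Lie algebra} at $y$, that is, the kernel of the Poisson tensor on $T_y^*\PP$, is isomorphic to the Lie algebra of traceless endomorphisms of $F_y$ \cite{GM}.

Let $y\notin\Sigma_m$. If $n$ is odd, then $F_y$ is stable, and the bracket on $\PP$ has rank $n-1$ at $y$. If $n$ is even, the rank is $n-2$ unless $F_y\cong M_\omega\oplus M_\omega$. Here $\omega$ runs over representatives of $\frac12\Gamma/\Gamma$, and $M_\omega$ is the line bundle with sections $\Theta_\ell(\omega)$.

In the last case the conormal Lie algebra is $\sltwo$ and the rank is $n-4$. For fixed $\omega$, these points of $\PP$ are parametrized by the base point free pencils in $H^0(M_\omega)$, which form an irreducible variety of dimension $n-4$. They are the locus where $\dim\Hom(M_\omega,F_y)\ge2$, so they form a closed subset of the semistable locus. Let $\Xi_\omega\subseteq\C^n$ be the closure of the cone over them. It is irreducible of dimension $n-3$.
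\end{note}

\begin{lem}\label{ranks}
{\rm(i)} Let $y\in\Sigma_d\setminus\Sigma_{d-1}$, with $1\le d\le m$. There is an analytic function $t$ near $y$ in $\PP$ such that $\{t,-\}$ vanishes at $y$ and acts on $T^*_y\PP$ with eigenvalues $1$ and $0$, of multiplicities $n-2d$ and $2d-1$. The bracket on $\C^n$ has rank $2d$ at $y$.

{\rm(ii)} An irreducible Poisson subvariety of $\C^n$ contained in $\Sigma_m$ is some $\Sigma_d$.

{\rm(iii)} Let $Y\not\subseteq\Sigma_m$ be an irreducible Poisson cone. If $n$ is odd, then $Y=\C^n$. If $n$ is even, then either $\dim Y\ge n-1$ or $Y$ is some $\Xi_\omega$.
\end{lem}

\begin{proof}
(i) By (\ref{geometry}), the conormal Lie algebra has an abelian ideal of dimension $n-2d$ and codimension one, on which a complementary element acts as the identity. Choose $t$ to vanish on the leaf through $y$ and to have this element as its differential. Then $\{t,-\}$ acts trivially on the cotangent space of the leaf, which has dimension $2d-2$. This gives the eigenvalues.

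The map $f\mapsto\operatorname{div}\{f,-\}$ on $R$ is a linear vector field of divergence zero, and it commutes with the Heisenberg group. By Schur's lemma it is a multiple of the Euler field, and hence it is zero.

Choose $x\in V$ with $x(y)\ne0$, and write $\{t,x\}=\alpha x$. The volume form on $\C^n$ is $x^{n-1}dx$ times a local volume form on $\PP$. So the vanishing of the divergence of $\{t,-\}$ at $y$ reads $n\alpha(y)+(n-2d)=0$, whence $\alpha(y)\neq0$. Since $dt$ lies in the kernel of the Poisson tensor of $\PP$ and pairs nontrivially with $dx$, the rank on $\C^n$ is $(2d-2)+2$.

Parts (ii) and (iii) follow by comparing dimensions with ranks.
\end{proof}

\section{Secant Ideals and Central Elements}

\begin{note}
(Following the string evaluations of \cite{OF}, \cite{Ode}.) Let $f\in A_N$, and let $\alpha\in\mathbb N^d$ with $|\alpha|=N$. Write $f_\alpha(u_1,\dots,u_d)$ for the value of $f$ at the $N$ points
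\[ u_i+\bigl(r-\tfrac{\alpha_i+1}{2}\bigr)\tau\qquad(1\le i\le d,\ 1\le r\le\alpha_i). \]
Let $I_d$ be the span of those homogeneous $f$ for which all $f_\alpha$ vanish. In particular, $I_0=A_+$.
\end{note}

\begin{lem}\label{strings}
For $0\le d\le m$, the space $I_d$ is a completely prime ideal, and $\Sigma_d$ is a component of $\cV(I_d)$ of maximal dimension. In particular, $\Sigma_d$ is Poisson.
\end{lem}

\begin{proof}
We may assume $d\ge1$. A term of \eqref{shuffle} vanishes if $z_i=z_j+\tau$ for some $i\in I$ and $j\in J$. So, when we evaluate on strings, $I$ must consist of an initial segment of each string. Hence
\[ (f*g)_\alpha(u)=\sum_{\beta+\gamma=\alpha}\kappa_{\beta\gamma}(u)\,f_\beta(u')\,g_\gamma(u''), \]
where $\kappa_{\beta\gamma}\ne0$ and $u',u''$ are translates of $u$. Thus $I_d$ is an ideal. Taking the lexicographically largest $\beta,\gamma$ with $f_\beta,g_\gamma\neq0$ shows that $A/I_d$ is a domain.

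The function $f_\alpha$ lies in $\Theta_{n\alpha_i}(0)$ in the variable $u_i$. There are $O(N^{d-1})$ choices of $\alpha$, so $\dim(A/I_d)_N=O(N^{2d-1})$ and $\dim\cV(I_d)\le2d$. At $h=0$, the $f_\alpha$ are, up to factorials, the coefficients of the restriction of the polynomial $f$ to the span of $u_1,\dots,u_d$. Hence $\bar I_d\subseteq\fp_d$.
\end{proof}

\begin{note}\label{local}
We recall the usual completion of $\cA$ at a point $y\in\PP$. Choose $x\in V$ with $x(y)\ne0$. Its powers form an Ore set in each $\cA/\varpi^N\cA$. Localize, take degree zero, pass to the limit over $N$, and complete at $y$.

The result is a complete local noetherian ring $\cD$, flat over $\fo$, with $\cD/\varpi\cD=\widehat\cO_{\PP,y}$. Conjugation by $x$ is an automorphism $\sigma$ of $\cD$ congruent to the identity modulo $h$. There is a graded homomorphism $\cA\to\cD^\bullet=\cD[x^{\pm1};\sigma]$.

An ideal of $\cD$ is \emph{saturated} if the quotient is $\varpi$-torsionfree. For a graded ideal $P$ of $A$, let $P_y$ be the degree zero part of $\cD^\bullet(P\cap\cA)$. Since localization and completion are exact, $P_y$ is a $\sigma$-stable saturated ideal whose reduction is the completion of $\bar P$.

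Conversely, let $\cJ$ be a proper $\sigma$-stable saturated ideal of $\cD$. The preimage of $\cJ\cD^\bullet$ spans a graded ideal $\cJ^\sharp$ of $A$, and
\[ P\subseteq\cJ^\sharp\iff P_y\subseteq\cJ . \]
In particular, $\cJ^\sharp$ is prime if $\cJ$ is prime and remains so as $\fo$ is enlarged.
\end{note}

\begin{prop}\label{unique}
Let $0\le d\le m$. Every graded ideal $P$ with $\cV(P)\supseteq\Sigma_d$ is contained in $I_d$. If, moreover, $P$ is prime and $\dim\cV(P)=2d$, then $P=I_d$.
\end{prop}

\begin{proof}
The case $d=0$ is clear. Otherwise, take $y$ and $t$ as in Lemma \ref{ranks}(i), and lift $t$ to $\tilde t\in\cD$. The derivation $\delta=h^{-1}[\tilde t,-]$ preserves the maximal ideal $\fm$ of $\cD$, and its eigenvalues on $\fm/\fm^2$ are $0$ and $1$. Decomposing each $\cD/\fm^r$ into generalized eigenspaces gives
\[ \cD=\prod_{\mu\in\mathbb N}\cD_\mu,\qquad \cD_\mu\cD_\nu\subseteq\cD_{\mu+\nu},\qquad \fo\subseteq\cD_0 . \]
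A saturated ideal is closed and $\delta$-stable, so it is the product of its components. Set $\cJ=\prod_{\mu>0}\cD_\mu$. This is a saturated ideal, and its reduction $\bar\cJ$ defines a smooth formal subscheme of dimension $2d-1$.

The image of $\Sigma_d$ in $\PP$ is a smooth Poisson subvariety of the same dimension near $y$. Its conormal space is an ideal of codimension one in the conormal Lie algebra, so it is the weight one space. Its ideal in $\widehat\cO_{\PP,y}$ is $\delta$-stable, and is therefore generated by elements of weight one. Thus this ideal is contained in $\bar\cJ$, and equals $\bar\cJ$ by dimension.

Now let $\cI$ be any saturated ideal with $\bar\cI\subseteq\bar\cJ$. Then $\cI_0\subseteq\varpi\cD_0$. Saturation gives $\cI_0=\varpi\cI_0$, and so $\cI_0=0$. That is, $\cI\subseteq\cJ$. Taking $\cI=\sigma^{\pm1}(\cJ)$ shows that $\cJ$ is $\sigma$-stable.

Taking $\cI=P_y$ shows that $\cJ^\sharp$ contains every graded ideal $P$ with $\cV(P)\supseteq\Sigma_d$. Also $\cV(\cJ^\sharp)\supseteq\Sigma_d$. If $P$ is prime and $\dim\cV(P)=2d$, then \eqref{drop} forces $P=\cJ^\sharp$. By Lemma \ref{strings}, this applies to $I_d$, so $\cJ^\sharp=I_d$.
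\end{proof}

In particular, $I_m\subset\dots\subset I_0$. The central elements in the next lemma are due to Odesskii and Feigin \cite{OF}; we include a proof. Put
\[ \Pi(z)=\prod_{i\ne j}\theta(z_i-z_j-\tau), \]
and, when $n$ is even, define elements of $S_\ell$ by
\[ c_v(z)=\theta(|z|-v)\,\theta(|z|+v)\,\Pi(z). \]
These span a two-dimensional space as $v$ varies.

\begin{lem}\label{central}
The minimal generators of $\fp_m$ lift to homogeneous central elements of $\cA$. For even $n$, the lifts may be taken among the $c_v$.
\end{lem}

\begin{proof}
Let $n$ be even. The reductions $\bar c_v$ vanish on the diagonals, so they lie in $\fp_m$, and by (\ref{geometry}i) they generate it. Write $c_v=\vartheta(|z|)\Pi(z)$, and let $f\in V$. Set $z_1=w+\tau/2$, $z_2=w-\tau/2$ and $z'=(z_3,\dots,z_{\ell+1})$. Only one term survives in each of $f*c_v$ and $c_v*f$, and in both cases it equals
\[ f(w)\,\vartheta(w+|z'|)\,\Pi(z')\,\frac{\theta(2\tau)}{\theta(\tau)}\prod_{j\ge3}\theta(z_2-z_j-\tau)\,\theta(z_j-z_1-\tau). \]
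By symmetry, the commutator vanishes, as a function of $z_1$, at the $n$ points $z_j\pm\tau$ with $j\geq2$. Their sum is generically not in $\Gamma$, so the commutator is zero.

Let $n$ be odd, and let $\bar c$ generate $\fp_m$. Since $\fp_m$ is Poisson, $\bar c^{-1}\{\bar c,-\}$ is a linear vector field. It commutes with the Heisenberg group and kills $\bar c$, so it is zero.

On $X=\C^n\setminus\Sigma_{m-1}$, the function $\bar c$ is a submersion and the bracket has rank $n-1$. So the fibers of $\bar c$ in $X$ are symplectic. As $\Sigma_{m-1}$ has codimension $3$, we have $H^1(X,\cO_X)=0$, and regular forms on $X$ are polynomial.

Suppose that $c\in\cA_n$ lifts $\bar c$ and is central modulo $h^{N+1}$, where $N\ge1$. Then $h^{-N-1}[c,-]$ reduces to a Poisson derivation $\xi$ of degree $n$ with $\xi(\bar c)=0$. Locally on $X$, the field $\xi$ is the image under the Poisson tensor of a $1$-form which is unique modulo $d\bar c$. Because $H^1(X,\cO_X)=0$, there is a global such form $\alpha$. We may take it homogeneous of weight $n$ for the scaling action.

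Since $\xi$ is Poisson, $d\alpha$ vanishes on the fibers of $\bar c$. The same gluing argument gives $d\alpha=d\bar c\wedge\beta$ for a polynomial $1$-form $\beta$ of weight $0$. But then $\beta=0$. Hence $\alpha$ is exact, and $\xi=\{\bar b,-\}$ for some $b\in\cA_n$. The element $c-h^Nb$ is central modulo $h^{N+2}$, and these corrections converge to a central lift.
\end{proof}

\begin{note}\label{center}
Let $C\subseteq A$ be the $K$-algebra generated by these central elements, and let $\bar C\subseteq R$ be its reduction. The generators of $\fp_m$ form a regular sequence, so $R$ is free over $\bar C$. Lifting a homogeneous basis shows that $C$ is a polynomial ring, in one or two variables, over which $A$ is free. The ideal $C_+A$ has reduction $\fp_m$. Hence it is completely prime, and it equals $I_m$ by Proposition \ref{unique}.

For a maximal ideal $\fm$ of $C$, the algebra $A/\fm A$ has associated graded ring $A/C_+A$, and so is a domain. Let $\fp$ be any prime of $C$. By freeness, two elements outside $\fp A$ both lie outside $\fm A$ for some maximal ideal $\fm\supseteq\fp$. Thus \emph{$\fp A$ is completely prime}. Likewise, primes of $\bar C$ generate Poisson primes of $R$.

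By a \emph{line} we mean a graded prime $\fl$ of $C$ with $\dim C/\fl=1$. For odd $n$, the only line is $0$. Lemma \ref{ranks} and Proposition \ref{unique} give:

(i) The graded primes containing $C_+$ are $I_0,\dots,I_m$.

(ii) For odd $n$, the only other graded prime is $0$.

(iii) For even $n$, suppose that $P$ is a graded prime and $P\cap C=\fl$ is a line. Then either $P=\fl A$, or the components of $\cV(P)$ of maximal dimension are among the $\Xi_\omega$. (If $\dim\cV(P)\geq n-1$, apply \eqref{drop} to $\fl A\subseteq P$.)
\end{note}

\section{The Exceptional Primes}

In this section $n=2\ell$ is even.

\begin{note}
For a parameter $v$, set $a=v+\ell(\ell-1)\eta$. Choose bases $\phi_p$ of $\Theta_\ell(a)$ and $\psi_q$ of $\Theta_\ell(-a)$, depending holomorphically on $a$. For $z=(z_1,\dots,z_{\ell-1})$, define the cofactors
\[ \phi^r(z)=(-1)^{r-1}\det\bigl(\phi_p(z_i)\bigr)_{p\ne r}, \]
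and define $\psi^q(z)$ in the same way. Now form $\ell\times\ell$ matrices
\[ \Phi_{pq}=\phi_p\psi_q\in S_1,\qquad \Phi'_{qr}(z)=\psi^q(z-\ell\eta)\,\phi^r(z+\ell\eta)\,\frac{\Pi(z)}{\Delta(z)^2}\in S_{\ell-1}. \]
The entries of $\Phi'$ are holomorphic and symmetric because each cofactor is antisymmetric. Counting zeros shows that they lie in $V$ in each variable.
\end{note}

\begin{lem}\label{factor}
After $\Phi'$ is multiplied by a nonzero scalar, $\Phi*\Phi'=c_v\cdot\mathrm{Id}$. At $\eta=0$, the determinant of $\Phi$ is a nonzero multiple of $\bar c_v$.
\end{lem}

\begin{proof}
Consider the term of $\sum_q\Phi_{pq}*\Phi'_{qr}$ with $I=\{i\}$. By \eqref{det},
\[ \sum_q\psi_q\bigl(z_i+(\ell-1)\eta\bigr)\,\psi^q\bigl(z_J-(\ell+1)\eta\bigr)=\kappa\,\theta(|z|+v)\,\Delta(z_J)\prod_{j\in J}\theta(z_i-z_j+\tau). \]
Put $z'=z+(\ell-1)\eta$. The whole sum is then a nonzero constant times
\[ \theta(|z|+v)\,\frac{\Pi(z)}{\Delta(z)}\sum_i(-1)^{i-1}\phi_p(z'_i)\,\phi^r(z'_J). \]
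The last sum is $\delta_{pr}\det(\phi_s(z'_i))$. By \eqref{det} again, this is a nonzero constant times $\delta_{pr}\,\theta(|z|-v)\Delta(z)$, which proves the first claim. At $\eta=0$, the determinant of $\Phi$ in $R$ is the function $\det(\phi_p(z_i))\det(\psi_q(z_i))$, and the second claim follows from \eqref{det}.
\end{proof}

\begin{note}\label{slice}
Fix $\omega$ and a point $y\in\Xi_\omega\setminus\Sigma_m$, and form $\cD$ as in (\ref{local}). We use the quantum Darboux--Weinstein decomposition (see \cite[\S3]{Los1}, \cite[\S3]{Los2}):
\[ \cD=\cW\mathbin{\widehat\otimes}_\fo\cU . \]
Here $\cW$ is the formal Weyl algebra, with relations $[p_i,q_i]=h$, quantizing the leaf through $y$, and $\cU$ is a flat quantization of the transverse slice. Every saturated ideal of $\cD$ has the form $\cW\mathbin{\widehat\otimes}\cI$ for a saturated ideal $\cI$ of $\cU$.

Take $\fo=\C[[h]]$ for the moment. The maximal ideal of $\cU$ is a Lie algebra under $h^{-1}[-,-]$, and is a pro-solvable extension of the conormal Lie algebra $\sltwo$. By the Levi--Malcev theorem it contains a copy of $\sltwo$. Thus $\cU$ is the completion of the $\fo$-algebra generated by $\sltwo$ with relations $XY-YX=h[X,Y]$. In particular, the leaf is locally the whole locus where the rank drops, so it coincides near $y$ with the image of $\Xi_\omega$.

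The center of $\cD$ is $\fo[[\Cas]]$, where $\Cas=H^2+2XY+2YX$ for the standard basis $X,H,Y$. Let $\rho_j$ be the simple $\sltwo$-module of dimension $j$. The rule $Z\mapsto h\rho_j(Z)$, for $Z\in\sltwo$, defines a homomorphism
\[ \pi_j:\cD\to\Mat_j(\cW),\qquad \pi_j(\Cas)=h^2(j^2-1), \]
which is surjective after inverting $h$. Its kernel $\cJ_j$ is prime and saturated, and the zero set of $\bar\cJ_j$ is the leaf.

Conversely, suppose that the reduction of a saturated ideal $\cW\mathbin{\widehat\otimes}\cI$ has the leaf as its zero set. Then $\cU/\cI$ is free of finite nonzero rank over $\fo$. After inverting $h$, it is a finite dimensional quotient of an enveloping algebra of $\sltwo$. Hence
\begin{equation}\label{inside}
\cW\mathbin{\widehat\otimes}\cI\subseteq\cJ_j\quad\text{for some } j.
\end{equation}
\end{note}

\begin{note}\label{Psi}
Fix one of the elements $c_{v_0}$, with $v_0\in\C$, whose reduction does not vanish at $y$, and call it $b$. Let $v\in\omega+h\fo$.

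At a point $y'$, the matrix $\bar\Phi$ represents the connecting map $\Hom(M_\omega,\cL)\to\Ext^1(M_\omega,\cO_E)$, whose kernel is $\Hom(M_\omega,F_{y'})$. So $\bar\Phi$ has corank $2$ along the leaf. Taking a Schur complement over $\cD$ transforms $\Phi x^{-1}$ and $x\Phi'b^{-1}$, by invertible row and column operations, into
\[ \operatorname{diag}(1_{\ell-2},\Psi)\quad\text{and}\quad\operatorname{diag}\bigl((c_v/b)1_{\ell-2},\Psi'\bigr),\qquad \Psi\Psi'=(c_v/b)\,1_2 . \]
Modulo $h$, the matrix $\Psi$ vanishes on the leaf, and $\Psi'$ is a unit multiple of its adjugate. Thus the entries of both matrices lie in the ideal generated by $h$ and $\sltwo$.

Write $c_\omega/b=f(\Cas)$, with $f\in\fo[[T]]$. Taking $v=\omega$ and applying $\pi_1$ gives $f(0)\in h^2\fo$. The form $\bar c_\omega$ is irreducible by (\ref{center}), so $\bar f$ has a simple zero at $0$. Therefore the scalars
\[ \lambda_j=\pi_j(c_\omega/b)=f\bigl(h^2(j^2-1)\bigr) \]
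are pairwise distinct and lie in $h^2\fo$.

By \eqref{inside}, each of $\sigma^{\pm1}(\cJ_j)$ lies in some $\cJ_i$. Each contains $c_\omega/b-\lambda_j$, so $i=j$. Thus $\cJ_j$ is $\sigma$-stable, and we define
\[ P_{\omega,j}=\cJ_j^\sharp,\qquad \fl_{\omega,j}=(c_\omega-\lambda_jb)C . \]
Then $P_{\omega,j}$ is a graded prime, $\cV(P_{\omega,j})\supseteq\Xi_\omega$, and $P_{\omega,j}\cap C=\fl_{\omega,j}$. These lines are pairwise distinct as $\omega$ and $j$ vary.

The map $v\mapsto[c_v]\in\PP^1$ has a simple branch point at $\omega$. Since $\lambda_j\in h^2\fo$, we can therefore enlarge $\fo$ and choose $v\in\omega+h\fo$ so that $c_v$ generates $\fl_{\omega,j}$. For this $v$, the element $c_v/b$ is a central unit times $\Cas-h^2(j^2-1)$.
\end{note}

It remains to exclude the possibility that the formal ideal $\cJ_j$ contracts to nothing more than $c_vA$.

\begin{lem}\label{jump}
With $v$ as just chosen, the $2j\times2j$ matrices $\pi_j(\Psi)$ and $\pi_j(\Psi')$ have ranks $j+1$ and $j-1$, in some order, over the quotient division ring of $\cW$.
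\end{lem}

\begin{proof}
Substitute $hZ$ for each $Z\in\sltwo$ in $\Psi$ and $\Psi'$, divide by $h$, and reduce modulo the maximal ideal of $\cW$. After rescaling, we obtain an identity over $U(\sltwo)$,
\[ (L+L_0)(L'+L_0')=\Cas-j^2+1, \]
where $L,L'$ have entries in $\sltwo$ and $L_0,L_0'\in\Mat_2(\C)$.

Comparing terms of degree two shows that $\det L$ is a nonzero multiple of the Casimir quadratic form. By Witt's theorem for the quadratic space $(\Mat_2(\C),\det)$, constant row and column operations reduce us to the case
\[ L=L'=\Omega=\begin{pmatrix}H&2Y\\2X&-H\end{pmatrix}. \]
Since $\Omega^2=\Cas-2\Omega$, we get $L_0\Omega+\Omega L_0'=2\Omega$ and $L_0L_0'=1-j^2$.

The first equation says that $(L_0-1)Z=Z(1-L_0')$ for every traceless $Z\in\Mat_2(\C)$. As $Z^2$ is scalar, we also have $Z(L_0-1)=(1-L_0')Z$. Hence $L_0-1$ commutes with all products of two traceless matrices, and so is a scalar $\kappa$. Thus $L_0=1+\kappa$ and $L_0'=1-\kappa$, and the second equation gives $\kappa=\pm j$.

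On $\C^2\otimes\rho_j$, the operator $\Omega$ satisfies $(\Omega+1)^2=j^2$ and has trace zero. Its eigenvalues $j-1$ and $-j-1$ therefore have multiplicities $j+1$ and $j-1$. So $\Omega+1\pm j$ has rank $j\pm1$. These are lower bounds for the ranks of $\pi_j(\Psi)$ and $\pi_j(\Psi')$. They are exact because $\pi_j(\Psi)\pi_j(\Psi')=0$.
\end{proof}

\begin{prop}\label{exceptional}
The prime $P_{\omega,j}$ has Goldie rank $j$, and $\GK A/P_{\omega,j}=n-3$. It is contained in $I_{m-1}$ but not in $I_m$. Every graded prime of $A$ meeting $C$ in a line $\fl$ is either $\fl A$ or one of the $P_{\omega,j}$.
\end{prop}

\begin{proof}
Let $\Lambda=A/P_{\omega,j}$. Let $D$ be the union of the quotient division rings of $\cW$ over all enlargements of $\fo$. Then $\Lambda$ embeds in the graded simple artinian ring $B=\Mat_j(D)[x^{\pm1};\sigma]$.

We claim that regular homogeneous elements of $\Lambda$ are invertible in $B$. They form an Ore set. So the elements of $B$ annihilated on the left by one of them form a graded right ideal $T$ which is also a left $\Lambda$-module. As $T$ is finitely generated, it is annihilated by a nonzero graded ideal $N/P_{\omega,j}$ of $\Lambda$. Then $\pi_j(N_y)$ annihilates $T$. This is a nonzero ideal of the prime noetherian ring $\pi_j(\cD)$, so it contains an invertible element of $\Mat_j(D)$. Hence $T=0$, and the claim follows.

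Thus the graded Goldie quotient ring of $\Lambda$ embeds in $B$. It is a $g\times g$ matrix ring over a graded division ring, where $g$ is the Goldie rank of $\Lambda$. Its diagonal matrix units all have rank $j/g$ over $D$. Hence the rank over $D$ of any homogeneous matrix over $\Lambda$ is a multiple of $j/g$. By Lemma \ref{jump}, the matrix $\Phi'$ has rank $j\pm1$. Therefore $g=j$.

Suppose that $P_{\omega,j}=c_vA$. Modulo $\bar c_\omega$, the matrix $\bar\Phi$ has rank $\ell-1$, since its adjugate is nonzero of degree less than $\ell$. So $\Phi$ has rank at least $\ell-1$ over the domain $A/c_vA$. There $\Phi\Phi'=0$ and $\Phi'\ne0$, so $\Phi'$ has rank one. Its rank over $D$ is then $j$, a contradiction. By (\ref{center}iii), $\dim\cV(P_{\omega,j})=n-3$.

It follows that $\Xi_\omega$ is Poisson and that $P_{\omega,j}\not\subseteq I_m$. The zero set of $\bar b$ in $\Xi_\omega$ is a Poisson cone of dimension $n-4$ inside $\Sigma_m$, so it is $\Sigma_{m-1}$. By Proposition \ref{unique}, $P_{\omega,j}\subseteq I_{m-1}$.

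Finally, let $P\ne\fl A$ be a graded prime meeting $C$ in a line $\fl$. By (\ref{center}iii), $\dim\cV(P)=n-3$, and $\cV(P)$ coincides with some $\Xi_\omega$ near the chosen point $y$. By \eqref{inside}, $P\subseteq P_{\omega,j}$ for some $j$, and \eqref{drop} gives equality.
\end{proof}

\section{The Homeomorphisms}

For a prime $P$ of $A$, let $P^*$ be the largest graded ideal inside $P$; it is prime. We use the stratification theorem \cite[Theorem II.2.13]{BG} for the scaling action. It says that the primes with a given $P^*$ correspond, preserving inclusions, to the primes of the center $Z$ of the graded quotient ring of $A/P^*$. Here $Z$ is either a field $Z_0$ concentrated in degree zero, or $Z_0[z^{\pm1}]$ with $z$ homogeneous of nonzero degree.

\begin{lem}\label{all}
Every prime of $A$ is one of the following:

{\rm(a)} $\fp A$, for a prime $\fp$ of $C$;

{\rm(b)} $I_d$, for $0\le d<m$;

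{\rm(c)} ($n$ even) a prime $P$ with $P^*=P_{\omega,j}$.

\noindent For fixed $\omega$ and $j$, the ungraded primes in {\rm(c)} are maximal ideals and form a single orbit under scaling. Contraction maps them, finite-to-one, onto the maximal ideals $\fm\ne C_+$ of $C$ containing $\fl_{\omega,j}$.

The primitive ideals of $A$ are the primes which meet $C$ in a maximal ideal. They are also exactly the locally closed primes, and exactly the rational primes.
\end{lem}

\begin{proof}
We distinguish three cases.

\emph{Case 1: $P^*\supseteq C_+$.} Then $P^*=I_d$, and we show that $P=P^*$. This is clear for $d=0$. For $d\ge1$, it suffices to show that $Z=Z_0$.

Otherwise there are nonzero homogeneous $a,b\in A/I_d$, of different degrees, with $awb=bwa$ for all $w$. Then $ab=ba$ and $[a,w]b=[b,w]a$. By the proof of Proposition \ref{unique}, $A/I_d$ embeds in $(\cD/\cJ)[x^{\pm1};\sigma]\otimes K$. Let $\bar a,\bar b$ be the leading terms of $a,b$ with respect to $\varpi$. Then $\bar a/\bar b$ Poisson commutes with $V$ on a formal neighborhood in $\Sigma_d$, where the bracket is nondegenerate by Lemma \ref{ranks}. So $\bar a/\bar b$ is constant. This is impossible, as it has nonzero degree.

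\emph{Case 2: $P^*\cap C$ is a line $\fl$.} By (\ref{center}) and Proposition \ref{exceptional}, $P^*$ is $\fl A$ or $P_{\omega,j}$, and only finitely many graded primes properly contain it. Choose a regular homogeneous element $e$ of $\Lambda=A/P^*$ lying in all of these. Every nonzero graded ideal of $\Lambda$ contains a power of $e$, and so $Z_0\subseteq\bigcup_re^{-r}\Lambda$. Hence $Z_0$ has countable dimension over the uncountable algebraically closed field $K$, and $Z_0=K$.

Since $C/\fl\subseteq Z$, we get $Z=K[z^{\pm1}]$. Thus the ungraded primes over $P^*$ form one orbit under scaling. They map finite-to-one onto the maximal ideals $\fm\neq C_+$ containing $\fl$. If $P^*=\fl A$, they are the primes $\fm A$, since these already form such an orbit. If $P^*=P_{\omega,j}$, they are maximal, because a larger prime has the same contraction to $C$ and therefore the same graded part.

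In particular, $A/\fm A$ is simple whenever $\fm\ne C_+$ contains none of the $\fl_{\omega,j}$.

\emph{Case 3: $n$ is even and $P^*\cap C=0$.} Then $\fp=P\cap C$ contains no line. Suppose that $a\in P\setminus\fp A$. The $C/\fp$-module $A/P$ is torsionfree and is a countable union of finitely generated submodules $N_i\ni1$.

Consider the conditions $1\in\fm N_i$, $\ a\in\fm A$, and $\fm\supseteq\fl_{\omega,j}$ on a maximal ideal $\fm\supseteq\fp$. Each confines $\fm$ to a proper closed subset of the zero set of $\fp$. As $K$ is uncountable, some $\fm$ satisfies none of them. Then $P+\fm A$ is a proper ideal strictly containing $\fm A$, contrary to Case 2. Hence $P=\fp A$.

For the last statement, $A$ satisfies the Nullstellensatz, so locally closed primes are primitive and primitive ideals are rational \cite[II.7]{BG}. A rational prime meets $C$ in a maximal ideal. By the list above, such a prime lies in only finitely many other primes, and so it is locally closed.
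\end{proof}

We now transport the ideals of $A$ to $Q_n(E,\eta)$ by Lemma \ref{transfer}, keeping their names.

\begin{thm}\label{odd}
Let $n=2m+1\ge3$, let $\eta$ be generic, and let $Q=Q_n(E,\eta)$. There is a central element $c\in Q$ of degree $n$ such that the prime ideals of $Q$ are
\[ 0,\qquad (c-\lambda)Q\quad(\lambda\in\C^\times),\qquad cQ=I_m\subset I_{m-1}\subset\dots\subset I_0=Q_+ . \]
All are completely prime, all except $0$ are primitive, and $\GK Q/I_d=2d$. The rule
\[ 0\mapsto0,\qquad(\bar c-\lambda)R\mapsto(c-\lambda)Q,\qquad\fp_d\mapsto I_d \]
defines a homeomorphism $\pspec R\to\spec Q$, which restricts to a homeomorphism $\pprim R\to\prim Q$.
\end{thm}

\begin{proof}
The assertions about $Q$ follow from Lemmas \ref{strings} and \ref{all} and from (\ref{center}).

For $\lambda\ne0$, the fiber $\bar c=\lambda$ is irreducible of dimension $n-1$, and the bracket has rank $n-1$ at each of its points. So a Poisson subvariety which meets this fiber contains it. Together with Lemma \ref{ranks}(ii), this shows that the Poisson primes of $R$ are $0$, the $(\bar c-\lambda)R$, and the $\fp_d$. All except $0$ are Poisson primitive.

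The given rule is therefore an isomorphism of partially ordered sets. In both spaces, the closed sets are the finite unions of closures of points, so the rule is a homeomorphism.
\end{proof}

\begin{cor}\label{cores}
For odd $n$ and generic $\eta$, the space $\prim Q_n(E,\eta)$ is a topological quotient of $\C^n$, homeomorphic to the space of symplectic cores.
\end{cor}

\begin{proof}
The cores are the fibers $\bar c=\lambda\neq0$, the sets $\Sigma_d\setminus\Sigma_{d-1}$, and the origin. Each is a single symplectic leaf. A closed union of cores is thus a Poisson subvariety, and so the quotient topology agrees with the topology of $\pprim R$.
\end{proof}

\begin{thm}\label{even}
Let $n=2m+2\ge4$, let $\eta$ be generic, and let $Q=Q_n(E,\eta)$. There is a central polynomial subalgebra $C$, on two generators of degree $n/2$, such that the prime ideals of $Q$ are the following:

{\rm(a)} the completely prime ideals $\fp Q$, for $\fp\in\spec C$;

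{\rm(b)} the completely prime ideals $I_{m-1}\subset\dots\subset I_0$, which contain $I_m=C_+Q$;

{\rm(c)} for each $\omega\in\frac12\Gamma/\Gamma$ and $j\ge1$, a graded prime $P_{\omega,j}$ of Goldie rank $j$, with $\GK Q/P_{\omega,j}=n-3$;

{\rm(d)} for each $\omega$ and $j$, one scaling orbit of ungraded maximal ideals containing $P_{\omega,j}$.

\noindent The primes properly containing $P_{\omega,j}$ are those in {\rm(b)} and those in the corresponding orbit {\rm(d)}. The primitive ideals are the primes meeting $C$ in a maximal ideal.

The space $\spec Q$ is not homeomorphic to $\pspec R$. The space $\prim Q$ is homeomorphic neither to $\pprim R$ nor to the space of symplectic cores in $\C^n$.
\end{thm}

\begin{proof}
The list and the inclusions follow from Proposition \ref{exceptional} and Lemma \ref{all}.

Let $U$ be the complement in $\spec\bar C$ of the four lines $\bar c_\omega=0$. Over a closed point of $U$, the fiber of $\C^n\to\spec\bar C$ is irreducible of dimension $n-2$, and it misses $\Sigma_m$ and the $\Xi_\omega$. It is therefore a single symplectic leaf. Hence $\pspec R$ has a nonempty open subset homeomorphic to $U$, which contains no chain of four primes. Likewise, $\pprim R$ and the space of cores have nonempty open subsets in which every point is closed.

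On the other hand, every nonzero prime of $Q$ meets $C$ nontrivially. So every nonzero ideal $N$ of $Q$ contains a nonzero element $g\in C$. There are infinitely many lines $\fl_{\omega,j}$, so we can choose one of them, $\fl$, and a maximal ideal $\fm\supset\fl$ with $\fm\neq C_+$ and $g\notin\fm$. Let $P$ be a maximal ideal of type (d) lying over $\fm$. Then
\[ 0\subsetneq\fl Q\subsetneq\fm Q\subsetneq P \]
is a chain of primes not containing $N$, and its last two terms are primitive. Thus every nonempty open subset of $\spec Q$ contains a chain of four primes, and every nonempty open subset of $\prim Q$ contains two comparable points. This rules out the homeomorphisms.
\end{proof}

\begin{cor}
For $n\ge3$ and generic $\eta$, the algebra $Q_n(E,\eta)$ satisfies the Dixmier--Moeglin equivalence. All of its prime ideals are completely prime if and only if $n$ is odd. It has a nontrivial finite dimensional simple module if and only if $n=4$.
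\end{cor}

\begin{proof}
Only the last claim needs comment. The annihilator $P$ of a finite dimensional simple module satisfies $\GK Q/P^*\le1$. Apart from $Q_+$, the only graded primes with this property are the $P_{\omega,j}$ for $n=4$. In that case the maximal ideals in Theorem \ref{even}(d) have finite codimension, since they properly contain $P_{\omega,j}$.
\end{proof}

For $n=4$, this recovers, for generic $\eta$, the four series of finite dimensional simple modules classified in \cite{SS}.

\end{document}
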